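\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PSH}{\mathcal{PSH}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title[Holomorphic bijections and pluripolar sets]{Holomorphic Bijections, Maximality, and Pluripolar Sets in Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

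\begin{abstract}
In $\C^n$, holomorphic bijections are biholomorphic, locally pluripolar sets are pluripolar, and negligible sets are pluripolar. We prove that all three statements are false in infinite dimensions. Every domain in a separable infinite-dimensional Banach space is the image of the unit ball of $\ell^2$ under a holomorphic bijection, and the whole space is the image of $\ell^2$ under a polynomial bijection. These maps have nowhere continuous inverses, and they pull every plurisubharmonic function back to a maximal one. The theorems of Josefson and of Bedford and Taylor fail in every infinite-dimensional Banach space. In the positive direction, we prove that a countable union of pluripolar subsets of a separable Hilbert space is pluripolar.
\end{abstract}

\maketitle

\section{Introduction}

In 1913, Clements~\cite{Cle} proved that the Jacobian determinant of an injective holomorphic map from a domain in $\C^n$ into $\C^n$ has no zeros. By this theorem, which is often named after Osgood, a holomorphic bijection between domains in $\C^n$ is biholomorphic.

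A second determinant, that of the Levi form, underlies pluripotential theory. Its vanishing singles out the maximal plurisubharmonic functions of class $C^2$ (see e.g.~\cite{DGZ}, and~\cite{DH} for recent work on singular maximal functions). It also led to the solution of two problems of Lelong, who asked whether locally pluripolar sets and negligible sets are pluripolar. Josefson~\cite{Jos} answered the first question affirmatively in 1978. In 1982, Bedford and Taylor~\cite{BT} used the complex Monge--Amp\`ere operator to answer both.

Neither determinant is available in infinite dimensions. \AA hag, Czy\.z, Per\"al\"a, and Virtanen~\cite{ACPV} recently found a substitute for the second one in Hilbert spaces. They proved that a $C^2$ plurisubharmonic function $u$ is locally maximal exactly when its Levi operator $L_u$ is nowhere invertible, and that $u$ is maximal if $L_u$ is everywhere compact. Their examples exploit the gap between injective and invertible operators, and they ask how far the theory extends to rough functions. Here we decide whether the theorems of Clements, Josefson, and Bedford and Taylor survive the loss of the determinants.

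We begin with earlier work on bijections. A bounded linear bijection between Banach spaces has a bounded inverse. On the other hand, the injective map $x\mapsto(x_1^2,x_1^3,x_2^2,x_2^3,\dots)$ has zero differential at the origin. For examples of this kind see Suffridge~\cite{Suf} and Heath and Suffridge~\cite{HS}; their images are not open. For Fredholm maps, see Aurich~\cite{Aur}. Without injectivity there is much freedom, as shown by the holomorphic discs with dense range of Globevnik~\cite{Glo} and the smooth surjections of Bates~\cite{Bat}. It is an old question whether a holomorphic bijection between domains in Banach spaces must be biholomorphic. As far as we know, it has been open even for Hilbert spaces.

\begin{maintheorem}\label{A}
Let $Y$ be a separable infinite-dimensional complex Banach space.
\begin{enumerate}
\item There is a continuous polynomial bijection $F\colon\ell^2\to Y$ of degree at most $7$.
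\item For every domain $\Omega\subset Y$ there is a holomorphic bijection $F$ from the open unit ball of $\ell^2$ onto $\Omega$.
\end{enumerate}
In both cases $F$ can be chosen so that $DF(x)$ is compact for every $x$, the inverse $F^{-1}$ is discontinuous at every point, and $u\circ F$ is maximal for every plurisubharmonic function $u$ on the image of $F$.
\end{maintheorem}

Theorem~\ref{A} is proved in Theorem~\ref{thm:bij} and Corollary~\ref{cor:max}. The domain $\Omega$ need not be bounded, pseudoconvex, or simply connected. It may also be the unit ball of $\ell^2$ itself. We construct a family of maps, each of which is injective outside an analytic set $Z$ made of the branches of a tree. We then choose the parameters recursively, so that $Z$ is mapped bijectively onto the part of $\Omega$ missed by the complement of $Z$.

Pluripolar and negligible sets in infinite dimensions have been studied since the work of Lelong~\cite{Lel} and C\oe ur\'e~\cite{Coe}; see also Kiselman~\cite{Kis} and Dineen, Meise, and Vogt~\cite{DMV}. The definitions are recalled in Section~2. Our second result settles Lelong's two problems for all Banach spaces. We know of no earlier answer in any infinite-dimensional one.

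\begin{maintheorem}\label{B}
For a complex Banach space $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is finite-dimensional.
\item Every locally pluripolar subset of $X$ is pluripolar.
\item Every negligible subset of $X$ is pluripolar.
\item Every negligible subset of $X$ is a countable union of locally pluripolar sets.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{B} follows from~\cite{Jos,BT} and Theorems~\ref{thm:jos} and~\ref{thm:neg}. The proofs use Dvoretzky's theorem to find complex lines on which infinitely many polynomials are simultaneously constant.

One basic part of the theory does survive. In $\C^n$, the first assertion below is due to Siciak~\cite{Sic}.

\begin{maintheorem}\label{C}
Let $H$ be a separable complex Hilbert space. Every pluripolar subset of $H$ is contained in $\{w=-\infty\}$ for some $w\in\PSH(H)$ with $w(z)\le\log^+\|z\|$. A countable union of pluripolar subsets of $H$ is pluripolar.
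\end{maintheorem}

This is Corollary~\ref{cor:union}. The usual proof of the second assertion breaks down, because the members of a sequence of plurisubharmonic functions need not be bounded above on a common ball. We show instead that, with high probability, the endpoint of a bounded analytic martingale confines its whole path to a compact set.

Section~2 fixes the terminology. Sections~3, 4, and~5 prove Theorems~\ref{A}, \ref{B}, and~\ref{C}, and can be read independently. Section~6 contains open questions.

\section{Plurisubharmonic functions}

All Banach spaces are complex, and a domain is a nonempty connected open set. We write $\D$ for the open unit disc and $\T$ for the unit circle. The distance to the empty set is $+\infty$.

A function $u\colon\Omega\to[-\infty,\infty)$ on a domain belongs to $\PSH(\Omega)$ if it is upper semicontinuous, is not identically $-\infty$, and satisfies the submean inequality on every closed affine disc in $\Omega$. We use the following standard facts (see~\cite{Muj}). Such a function is finite on a dense set. Its composition with a holomorphic map defined on a domain is plurisubharmonic or identically $-\infty$. The same alternative holds for a series $\sum u_k$ of plurisubharmonic functions if $u_k\le c_k\psi$, where $\psi\ge0$ is continuous, $c_k\ge0$, and $\sum c_k<\infty$. In finite dimensions the set $\{u=-\infty\}$ has Lebesgue measure zero, and in $\C$ it meets every circle in a set of length zero.

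\begin{definition}
Let $\Omega$ be a domain in a Banach space $X$, and let $E\subset X$.
\begin{enumerate}
\item As in~\cite{ACPV}, $u\in\PSH(\Omega)$ is \emph{maximal} if $v\le u$ on $G$ whenever $G$ is bounded and open, $\overline G\subset\Omega$, $v$ is plurisubharmonic on $G$, and $\limsup_{z\to\xi}v(z)\le u(\xi)$ for all $\xi\in\partial G$.
\item $E$ is \emph{pluripolar in} $\Omega$ if some $w\in\PSH(\Omega)$ equals $-\infty$ on $E\cap\Omega$. It is \emph{pluripolar} if this holds for $\Omega=X$, and \emph{locally pluripolar} if it holds for some ball about each point of $E$.
\item $E$ is \emph{negligible} if $E\subset\{u<u^*\}$, where $u=\sup_ku_k$ for a sequence $u_k\in\PSH(X)$ that is locally uniformly bounded above, and $u^*$ is the upper semicontinuous regularization of $u$.
\end{enumerate}
\end{definition}

The next lemma replaces Lebesgue measure. It is a probabilistic form of the known fact that countably many pluripolar sets cannot cover an open set (compare~\cite{Coe}).

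\begin{lemma}\label{lem:gauss}
Let $B$ be a convex domain in a Banach space, let $w\in\PSH(B)$, and let $\sum_l\|v_l\|<\infty$. Assume that $w$ is finite at some point of $B\cap\spn\{v_l\}$. If $\xi_l$ are independent standard complex Gaussian variables and $S=\sum_l\xi_lv_l$, then
\[
\Prob\bigl(S\in B\text{ and }w(S)=-\infty\bigr)=0.
\]
\end{lemma}

\begin{proof}
The partial sum $S_n$ has a density on $V_n=\spn\{v_1,\dots,v_n\}$. For large $n$, the function $w$ is not identically $-\infty$ on the convex set $B\cap V_n$. Hence $w(S_n)$ is almost surely finite on the event $A_n$ that the disc $S_n+\overline\D\,(S-S_n)$ lies in $B$. Then $w(S_n+e^{i\theta}(S-S_n))$ is finite for almost every $\theta$. Rotating $S-S_n$ changes neither $A_n$ nor the law of $(S_n,S-S_n)$. By Fubini's theorem, $w(S)$ is almost surely finite on $A_n$. If $S\in B$, then $A_n$ occurs for all large $n$.
\end{proof}

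\section{Holomorphic bijections}

In this section $Y$ is a separable infinite-dimensional Banach space. We treat the two parts of Theorem~\ref{A} together. Thus either $R=\infty$ and $\Omega=Y$, or $R=1$ and $\Omega$ is any domain in $Y$. Put $\Delta(y)=\dist(y,Y\setminus\Omega)$. After a translation and a dilation, we may assume that $\Delta(0)>40$.

By a theorem of Ovsepian and Pe\l czy\'nski~\cite{OP}, $Y$ has a sequence of unit vectors with dense span and with uniformly bounded biorthogonal functionals. We index them as $e_{n,j}$ and $e_{n,j}^*$, with $n\ge0$ and $j\ge1$, and we fix $M\ge1$ with $\|e^*_{n,j}\|\le M$. Put
\[
Y_n=\spn\{e_{m,j}:m<n,\ j\ge1\},\qquad Y_\infty=\bigcup_nY_n.
\]
Then $e^*_{n,j}$ vanishes on $Y_s$ for $s\le n$. In particular, $e^*_{n,j}\to0$ uniformly on compact sets as $n\to\infty$. We fix a sequence $(c^l)$ in $Y_\infty$ that is dense in $Y$.

We first cover $\Omega$ by balls whose centers are reached by holomorphic discs. Discs that follow a given path are a familiar device; compare~\cite{Glo}.

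\begin{lemma}\label{lem:discs}
There are a countably infinite set $I$ and, for $i\in I$, holomorphic maps $(\varphi_i,w_i)\colon\{|z|<R\}\to Y\times\C$ and numbers $a_i\ge1/2$, $b_i>0$ with $a_i^2+b_i^2<R^2$, such that the following hold.
\begin{enumerate}
\item Each $\varphi_i$ takes its values in some $Y_n$. For $|z|\le3/4$ we have $\|\varphi_i(z)\|\le|z|^5$ and $|w_i(z)|\le|z|^5$.
\item With $\rho_i=e^{w_i(a_i)}$, the open balls with centers $\varphi_i(a_i)$ and radii $32^{-3}|\rho_i|b_i^5$ cover $\Omega$.
\item If $R=\infty$, then $w_i=0$ and $\varphi_i(z)=z^5\varphi_i(1)$. If $R=1$, then
\[
\Delta(\varphi_i(z))>10|e^{w_i(z)}|+1-|z|^2\qquad(z\in\D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $R=\infty$, take $a_i=1+\|c^i\|$, $b_i=1$, and $\varphi_i(z)=(z/a_i)^5c^i$.

Let $R=1$ and fix $y\in\Omega$. The set $W=\{(x,w):\Delta(x)>10|e^w|\}$ is a domain in $Y\times\C$ that contains the origin and projects onto $\Omega$. Approximating a path by its Bernstein polynomials, we find a polynomial map $\pi=(\pi_1,\pi_2)\colon\C\to Y\times\C$ with $\pi(0)=0$, $\pi_1(1)=y$, and $\pi([0,1])\subset W$. Choose $\eta\in(0,1)$ and a bounded convex open set $V\supset[0,1]$ on which $\Delta(\pi_1)>10|e^{\pi_2}|+2\eta$. Let $\chi\colon\D\to V$ be conformal, with $\chi(0)=0$ and $\chi(\tau)=1$ for some $\tau\in(0,1)$. Put
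\[
(\varphi,w)(z)=\pi(\chi(z^m)),\qquad a=\tau^{1/m}.
\]
By the Schwarz lemma, $\|\varphi(z)\|$ and $|w(z)|$ are at most $C|z|^m$, with $C$ independent of $m$. Take $m\ge5$ so large that $a\ge1/2$, that $C|z|^m\le|z|^5/2$ for $|z|\le3/4$, and that $C|z|^m\le1$ when $1-|z|^2\ge\eta$. Then the inequality in (3) holds with a margin of $\eta$. This is clear if $1-|z|^2<\eta$, and otherwise $|w(z)|\le1$ and $\Delta(\varphi(z))>39>10e+2$.

Choose $b>0$ with $a^2+b^2<1$. Now replace the nonconstant coefficients of $\pi_1$ by nearby vectors of $Y_\infty$. This changes $\varphi(z)$ by at most $\varepsilon|z|^m$, with $\varepsilon$ as small as we wish. For small $\varepsilon$ we obtain (1), (3), and $\|\varphi(a)-y\|<32^{-3}|e^{w(a)}|b^5$. Since $\Omega$ is Lindel\"of, countably many of these balls cover it. If finitely many suffice, we repeat one of them.
\end{proof}

Let $T$ be the tree of finite sequences $s=(i,l_2,\dots,l_k)$, where $k\ge1$, $i\in I$, and the $l_\nu$ are positive integers. We write $|s|=k$ and regard $I$ as the first level of $T$. The parent $s^-$ is obtained by deleting the last entry of $s$. Put $c_i=\varphi_i(a_i)$ for $i\in I$, and
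\[
a_s=2^{-k}b_i,\qquad c_s=c^{l_k},\qquad\rho_s=\rho_i\qquad(k\ge2).
\]
For all $k\ge1$, put $\delta_s=32^{-k-2}|\rho_i|b_i^5$. Then
\begin{equation}\label{eq:delta}
\delta_s+\delta_{s^-}\le|\rho_s|a_s^5\qquad(|s|\ge2).
\end{equation}
List the nodes so that parents precede their children, and give them rapidly increasing positive numbers. We identify each node with its number, and we give the empty sequence the number $0$. In this way we arrange that
\[
s^-<s,\qquad c_s\in Y_s,\qquad\varphi_i\text{ takes its values in }Y_i.
\]
Put $T_0=T\cup\{0\}$ and $U=\{x\in\ell^2(T):\|x\|<R\}$. We use the conventions $x_0=1$ and $a_0=1$.

A \emph{parameter} is a family $\theta=(y_s,d_s)_{s\in T}$ with $y_s\in Y_s$, $\|y_s\|\le1$, and $d_s\in\{0,1\}$. Consider the polynomials
\begin{equation}\label{eq:eqs}
x_s(x_s-a_s),\quad d_sx_s\quad(s\in T),\qquad
\frac{x_r}{a_r}-\sum_{s^-=r}\Bigl(\frac{x_s}{a_s}\Bigr)^3\quad(r\in T_0).
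\end{equation}
They are continuous for the norm of $\ell^3(T)$, since $\inf\{a_s:s^-=r\}>0$. At a common zero, each $x_s/a_s$ is $0$ or $1$. Moreover, a node with value $1$ has exactly one child with value $1$, and a node with value $0$ has none. Hence the common zero set $Z_\theta$ consists of the vectors $x^\beta$, where $\beta$ is an infinite branch along which $d_s=0$, and $x^\beta_s$ equals $a_s$ on $\beta$ and $0$ elsewhere. Since $a_i^2+b_i^2<R^2$, we have $Z_\theta\subset U$. That analytic sets in Banach spaces can have such a topology goes back to Douady~\cite{Dou}.

Enumerate the products $x_tg(x)$, with $t\in T_0$ and $g$ in the list~\eqref{eq:eqs}, as $q_1,q_2,\dots$, in an order independent of $\theta$. Multiply them by positive constants, also independent of $\theta$, so that
\[
|q_j(x)|\le2^{-j}\max\{1,\|x\|\}^4.
\]
Each $q_j$ involves at most one of the numbers $d_s$. For $x\in U$, put $\rho(x)=\exp\sum_{i\in I}w_i(x_i)$ and
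\begin{equation}\label{eq:F}
F_\theta(x)=\sum_{i\in I}\varphi_i(x_i)+\rho(x)\Bigl(\sum_{n\in T_0}\sum_{j\ge1}x_n^3q_j(x)e_{n,j}+\sum_{s\in T\setminus I}x_s^5y_s\Bigr).
\end{equation}
We write $\theta^m\to\theta$ if, at each node, $\theta^m$ agrees with $\theta$ for all large $m$.

\begin{lemma}\label{lem:basic}
The map $F_\theta\colon U\to\Omega$ is holomorphic and has compact differentials. If $R=\infty$, it is a continuous polynomial of degree at most $7$.

Suppose that $\theta^m\to\theta$, that $(x^m)$ is a bounded sequence in $U$, and that $x^m\to x\in U$ in the norm of $\ell^3(T)$. Then $F_{\theta^m}(x^m)\to F_\theta(x)$. The corresponding statement holds for $\rho$ and for each $q_j$.
\end{lemma}

\begin{proof}
Near a given point of $U$, all coordinates outside a fixed finite set have modulus at most $3/4$. By Lemma~\ref{lem:discs}(1), all the series converge absolutely and have locally uniformly bounded partial sums. Thus $F_\theta$ is holomorphic. The assertion for $R=\infty$ follows from Lemma~\ref{lem:discs}(3). By the Cauchy estimates, $\|Dq_j(x)\|\le C_x2^{-j}$, and $\|\varphi_i'(z)\|\le C|z|^4$ for $|z|\le1/4$. Termwise differentiation therefore expresses $DF_\theta(x)$ as an absolutely convergent series of operators of rank at most one, so it is compact.

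In the last assertion, every term of each series converges. The tails are uniformly small, because $\sup_m\sum_{s>n}|x^m_s|^3\to0$ as $n\to\infty$.

It remains to show that $F_\theta(U)\subset\Omega$ when $R=1$. Choose $i\in I$ with $|x_i|$ largest. The other coordinates in $I$ have modulus less than $3/4$, and the sum of the fifth powers of their moduli is at most $1-|x_i|^2$. The expression in parentheses in~\eqref{eq:F} has norm at most $3$. Hence
\[
\|F_\theta(x)-\varphi_i(x_i)\|\le1-|x_i|^2+3e\,|e^{w_i(x_i)}|<\Delta(\varphi_i(x_i)).\qedhere
\]
\end{proof}

The functional $e^*_{n,j}$ annihilates $\varphi_i(x_i)$ for $i\le n$ and $y_s$ for $s\le n$. Thus, if $n\in T_0$ and $|x_s|\le3/4$ for all $s>n$, then
\begin{equation}\label{eq:tri}
\bigl|e^*_{n,j}(F_\theta(x))-\rho(x)q_j(x)x_n^3\bigr|\le M(1+|\rho(x)|)\sum_{s>n}|x_s|^5.
\end{equation}
The next two lemmas rest on this estimate.

\begin{lemma}\label{lem:inj}
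For every parameter $\theta$, the map $F_\theta$ is injective on $U\setminus Z_\theta$.
\end{lemma}

\begin{proof}
Let $x\ne x'$ be points of $U\setminus Z_\theta$. We claim that the nonzero sequences $(q_j(x))_j$ and $(q_j(x'))_j$ are linearly independent. Suppose that the second is $\lambda$ times the first, so that $\lambda\ne0$. Choose $g$ in~\eqref{eq:eqs} with $g(x)\ne0$. Then $g(x')=\lambda g(x)$ and $x_t'g(x')=\lambda x_tg(x)$ for every $t$. This gives $x'=x$, and the claim follows.

Suppose that $F_\theta(x)=F_\theta(x')$. Choose two indices $j$ for which the matrix with rows $(\rho(x)q_j(x),\rho(x')q_j(x'))$ is invertible, and put $\mu_n=\max\{|x_n|,|x'_n|\}$. By~\eqref{eq:tri}, there is $C\ge1$, independent of $n$, such that
\begin{equation}\label{eq:mu}
\mu_n^3\le C\sum_{s>n}\mu_s^5
\end{equation}
whenever $n\in T_0$ and $\mu_s\le3/4$ for all $s>n$. Choose $N$ with $\sum_{s>N}\mu_s^2\le1/(2C)$. Then $\sup_{n>N}\mu_n^3\le\frac12\sup_{n>N}\mu_n^3$, so $\mu_n=0$ for $n>N$. Since $\mu_0=1$, there is a largest $n\in T_0$ with $\mu_n\ne0$. For this $n$, \eqref{eq:mu} is false.
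\end{proof}

The image of $U\setminus Z_\theta$ depends on the whole parameter. We now divide it into countably many pieces, in such a way that the absence of a point from a piece is decided by finitely many entries of $\theta$.

Fix finite numbers $R_L<R$ increasing to $R$, and enumerate the triples $(j,L,N)$ of positive integers by $k=1,2,\dots$. For the $k$th triple, let $K_k(\theta)$ be the set of $x$ such that
\[
\|x\|\le R_L,\qquad|\rho(x)|\le L,\qquad|\rho(x)q_j(x)|\ge\frac1L,\qquad\sum_{s>N}|x_s|^2\le\frac1{4ML^2}.
\]
Then $\bigcup_kK_k(\theta)=U\setminus Z_\theta$. Let $C_{k,n}$ be the closure of the union of the sets $F_{\theta'}(K_k(\theta'))$, taken over all parameters $\theta'$ that agree with $\theta$ at the nodes $s<n$. The sets $C_{k,n}$ decrease with $n$, and $C_{k,n}$ depends only on the entries of $\theta$ at the nodes $s<n$.

\begin{lemma}\label{lem:closed}
For every parameter $\theta$ and every $k$, we have $\bigcap_nC_{k,n}=F_\theta(K_k(\theta))$.
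\end{lemma}

\begin{proof}
The right side is clearly contained in the left. Let $y\in\bigcap_nC_{k,n}$. There are $\theta^m\to\theta$ and $x^m\in K_k(\theta^m)$ with $y^m:=F_{\theta^m}(x^m)\to y$. For nodes $n>N$, estimate~\eqref{eq:tri} gives
\[
\frac1L|x^m_n|^3\le|e^*_{n,j}(y^m)|+\frac1{2L}\sup_{s>n}|x^m_s|^3.
\]
Hence
\[
\sup_{s\ge n}|x_s^m|^3\le2L\sup_{s\ge n}|e^*_{s,j}(y^m)|.
\]
Since $\{y^m\}$ is relatively compact, the right side tends to zero as $n\to\infty$, uniformly in $m$. A subsequence of $(x^m)$ therefore converges in the supremum norm to some $x$. Being bounded in $\ell^2(T)$, it also converges in $\ell^3(T)$. By Fatou's lemma and Lemma~\ref{lem:basic}, we have $x\in K_k(\theta)$ and $F_\theta(x)=y$.
\end{proof}

We now choose the parameter. The argument adapts the Lusin scheme by which a Polish space is shown to be a bijective continuous image of a closed subset of the Baire space~\cite[Theorem~7.9]{Kec}. The difference is that the set to be covered depends on the scheme itself.

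\begin{theorem}\label{thm:bij}
There is a parameter $\theta$ for which $F_\theta\colon U\to\Omega$ is bijective.
\end{theorem}

\begin{proof}
We go through the nodes in increasing order. At the node $s$ we define a closed set $B_s\subset Y$, the set
\[
A_s=B_s\setminus\bigcup\{B_t:t^-=s^-,\ t<s\},
\]
and the entry $(y_s,d_s)$. Since $A_s$ is a difference of closed sets, we can also fix closed sets $A_{s,1}\subset A_{s,2}\subset\cdots$ with union $A_s$.

For $s\in I$, let $B_s$ be the closed ball $\overline B(c_s,\delta_s)$. For $|s|=k+1\ge2$, let
\[
B_s=\overline B(c_s,\delta_s)\cap A_{s^-,s}\cap\{y:\dist(y,C_{k,s})\ge1/s\}.
\]
This uses only entries that have already been chosen. Put $d_s=1$ if $A_s$ is empty, and $d_s=0$ otherwise. If $|s|\ge2$ and $A_s\ne\emptyset$, put
\[
y_s=\frac{c_s-c_{s^-}}{\rho_sa_s^5}\in Y_s.
\]
In that case the balls $\overline B(c_s,\delta_s)$ and $\overline B(c_{s^-},\delta_{s^-})$ meet, so $\|y_s\|\le1$ by~\eqref{eq:delta}. In all other cases put $y_s=0$. This defines $\theta$, which we now omit from the notation.

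We claim that for every node $r$ with $|r|=k\ge1$,
\begin{equation}\label{eq:part}
A_r\setminus F(K_k)=\bigsqcup_{s^-=r}A_s.
\end{equation}
The sets on the right are disjoint, and their union is that of the sets $B_s$. Each $B_s$ lies in $A_r$ and misses $C_{k,s}\supset F(K_k)$. Conversely, let $y\in A_r\setminus F(K_k)$. By Lemma~\ref{lem:closed}, $y$ has positive distance from some $C_{k,n}$. Thus $y\in A_{r,s}$ and $\dist(y,C_{k,s})\ge1/s$ for all large $s$. The children of $r$ have a common radius $\delta_s$, and their centers are dense in $Y$. Hence $y\in\overline B(c_s,\delta_s)$ for infinitely many children $s$, and~\eqref{eq:part} follows.

Let $x^\beta\in Z$, and let $i$ be the first node of $\beta$. All $q_j$ vanish at $x^\beta$, and $\rho(x^\beta)=\rho_i$. Therefore
\[
F(x^\beta)=c_i+\sum_{s\in\beta,\ s\ne i}(c_s-c_{s^-})=\lim_{s\in\beta}c_s.
\]
Along $\beta$, the closed sets $B_s$ are nonempty, lie in $\overline B(c_s,\delta_s)$, and satisfy $B_s\subset A_{s^-}\subset B_{s^-}$ for $s\ne i$. Since $\delta_s\to0$ along $\beta$, it follows that
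\begin{equation}\label{eq:branch}
\bigcap_{s\in\beta}A_s=\bigcap_{s\in\beta}B_s=\{F(x^\beta)\}.
\end{equation}
The sets $A_s$ of distinct siblings are disjoint, so $F$ is injective on $Z$. By~\eqref{eq:part} and~\eqref{eq:branch}, $F(Z)$ is disjoint from $\bigcup_kF(K_k)=F(U\setminus Z)$. Together with Lemma~\ref{lem:inj}, this proves that $F$ is injective on $U$.

Finally, let $y\in\Omega\setminus F(U\setminus Z)$. By Lemma~\ref{lem:discs}(2), $y\in A_i$ for some $i\in I$. Repeated use of~\eqref{eq:part} gives an infinite branch $\beta$ with $y\in A_s$ for all $s\in\beta$. Then $x^\beta\in Z$, and $F(x^\beta)=y$ by~\eqref{eq:branch}.
\end{proof}

The maximality assertion below is obtained by restricting to a sequence of complex lines, as in~\cite[Section~4]{ACPV}.

\begin{corollary}\label{cor:max}
Let $F$ be the bijection of Theorem~\ref{thm:bij}. Then $F^{-1}$ is discontinuous at every point, and $u\circ F$ is maximal in $U$ for every $u\in\PSH(\Omega)$.
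\end{corollary}

\begin{proof}
Let $h_m$ have $m$ coordinates equal to $m^{-1/2}$ and all others zero. Then $\|h_m\|=1$, while $h_m\to0$ in $\ell^3(T)$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:flat}
F(x+\lambda_mh_m)\to F(x)
\end{equation}
whenever $(\lambda_m)$ is bounded and the points $x$ and $x+\lambda_mh_m$ lie in $U$. Taking a small constant $\lambda_m\neq0$ shows that $F^{-1}$ is discontinuous at $F(x)$.

Since $F$ is onto, $u\circ F\in\PSH(U)$. Let $G$ and $v$ be as in the definition of maximality, and let $x\in G$. The set $G_m=\{\lambda\in\C:x+\lambda h_m\in G\}$ is bounded and open, and its boundary points correspond to points of $\partial G$. The upper semicontinuous function $u(F(x+\lambda h_m))$ attains its maximum over $\partial G_m$ at some $\lambda_m$. By the planar maximum principle, $v(x)\le u(F(x+\lambda_mh_m))$. Since $|\lambda_m|\le\operatorname{diam}G$, \eqref{eq:flat} and upper semicontinuity give $v(x)\le u(F(x))$.
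\end{proof}

\section{Pluripolar and negligible sets}

In Hilbert space, the failure of Josefson's theorem can be seen directly.

\begin{example}
Let $H^2$ be the Hardy space of the disc, with variable $\zeta$, and let
\[
\Gamma=\{(t,g)\in\D\times H^2:g(t)=0\}.
\]
This is the zero set of a holomorphic function, so it is locally pluripolar. If $|a|>1$ and $g\in H^2$, the complex line
\[
t\longmapsto\Bigl(t,\frac{\zeta-t}{\zeta-a}\,g\Bigr)
\]
passes through $(a,g)$ and lies in $\Gamma$ for $|t|<1$. A plurisubharmonic function on $\C\times H^2$ that equals $-\infty$ on $\Gamma$ would therefore equal $-\infty$ on an open set. Thus $\Gamma$ is not pluripolar. \hfill$\Box$
\end{example}

A general Banach space has no such multiplication operators. We use finite-dimensional Euclidean quotients instead. Dvoretzky's theorem, in its complex form (see~\cite{Mil}), states that every finite-dimensional Hilbert space embeds with distortion at most $2$ in every infinite-dimensional Banach space.

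\begin{lemma}\label{lem:dvo}
Let $Y$ be an infinite-dimensional Banach space, and let $H_1,H_2,\dots$ be finite-dimensional Hilbert spaces. There are operators $Q_k\colon Y\to H_k$ with $\|Q_k\|\le1$ and finite-dimensional subspaces $E_k\subset Y$ such that $Q_jE_k=0$ for $j\ne k$, and every $p\in H_k$ equals $Q_ky$ for some $y\in E_k$ with $\|y\|\le8\|p\|$.
\end{lemma}

\begin{proof}
Suppose that $Q_j$ and $E_j$ have been chosen for $j<k$, and put $\Phi=\sum_{j<k}Q_j^*H_j^*$. Choose a finite-dimensional space $E\supset\sum_{j<k}E_j$ such that $\|\phi\|\le2\|\phi|_E\|$ for $\phi\in\Phi$. Dvoretzky's theorem gives a linear map $J\colon H_k^*\to E^\perp\subset Y^*$ with $\|\xi\|/2\le\|J\xi\|\le\|\xi\|$. Define $Q_k$ by $\xi(Q_ky)=(J\xi)(y)$. Then $\|Q_k\|\le1$ and $Q_kE=0$.

For $\phi\in\Phi$ we have $\|\phi\|\le2\|\phi+J\xi\|$, and hence $\|J\xi\|\le3\|\phi+J\xi\|$. The norm of $J\xi$ on $\bigcap_{j<k}\ker Q_j$ is therefore $\dist(J\xi,\Phi)\ge\|\xi\|/6$. By compactness, this intersection contains a finite-dimensional space $E_k$ on which every $J\xi$ has norm at least $\|\xi\|/8$. The lifting property follows by duality.
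\end{proof}

For the rest of this section, $X$ is an infinite-dimensional Banach space. We write $X=\C^2\oplus Y$ and denote its points by $(t,\alpha,y)$. Let $O\subset\D$ be a nonempty open set, to be specified in each theorem. For a polynomial $g(\zeta)$, put $\|g\|_O^2=\pi^{-1}\int_O|g|^2\,dA$. By the Cauchy estimates near $a$, there are constants $C_a$, locally bounded in $a\in O$ and independent of $g$, such that
\begin{equation}\label{eq:div}
|g(a)|\le C_a\|g\|_O,\qquad\Bigl\|\frac{g-g(a)}{\zeta-a}\Bigr\|_O\le C_a\|g\|_O.
\end{equation}
Put $m_k=16^k$ and $d_k=32^k$. Let $H_k$ be the space of polynomials
\[
p(\zeta,\beta)=\sum_{0\le l<m_k}p_l(\zeta)\beta^l,\qquad\deg p_l\le d_k,\qquad\|p\|^2=\sum_l\|p_l\|_O^2.
\]
With $Q_k$ and $E_k$ from Lemma~\ref{lem:dvo}, define
\[
f_k(t,\alpha,y)=2^{-k}(Q_ky)(t,\alpha),\qquad S=\{x\in X:|f_k(x)|\le1\text{ for all }k\}.
\]
Each $f_k$ is a nonzero continuous polynomial that is linear in $y$. For $\alpha\in\T$, put $\nu(\alpha,y)=\sup_k\|f_k(\cdot,\alpha,y)\|_O$. By Parseval's identity,
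\begin{equation}\label{eq:nu}
\frac1{2\pi}\int_0^{2\pi}\nu(e^{i\theta},y)^2\,d\theta\le\sum_k4^{-k}\|Q_ky\|^2\le\|y\|^2.
\end{equation}

\begin{lemma}\label{lem:line}
Let $a\in O$, $\alpha\in\T$, and $\nu(\alpha,y)<\infty$. There is an affine map $L\colon\C\to y+\overline{\spn}\bigcup_kE_k$ with $L(a)=y$ and
\[
|f_k(t,\alpha,L(t))|\le C_a\,\nu(\alpha,y)\qquad(t\in\C,\ k\ge1).
\]
\end{lemma}

\begin{proof}
Put $g_k=(Q_ky)(\cdot,\alpha)$ and $h_k=(g_k-g_k(a))/(\zeta-a)$. The polynomial
\[
p_k(\zeta,\beta)=\frac{h_k(\zeta)}{m_k}\sum_{0\le l<m_k}(\bar\alpha\beta)^l
\]
satisfies $p_k(\cdot,\alpha)=h_k$ and $\|p_k\|=4^{-k}\|h_k\|_O\le2^{-k}C_a\nu(\alpha,y)$. Summing the liftings of the $p_k$, we find $y'\in\overline{\spn}\bigcup_kE_k$ with $Q_ky'=p_k$ for all $k$. For $L(t)=y-(t-a)y'$ we get
\[
2^kf_k(t,\alpha,L(t))=g_k(t)-(t-a)h_k(t)=g_k(a),
\]
and~\eqref{eq:div} gives the estimate.
\end{proof}

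\begin{theorem}\label{thm:jos}
There is a closed locally pluripolar set in $X$ that is not pluripolar.
\end{theorem}

\begin{proof}
Take $O=\D$ and $E=S\cap\{|t|=2\}$. On the domain $\{|t|>1\}$, consider
\[
w=\sum_k\frac1{d_k}\log|t^{-d_k}f_k|.
\]
The monomials $\zeta^l$ are orthogonal and $\|\zeta^l\|_O^2=1/(l+1)$. Hence
\[
|t^{-d_k}f_k|\le(d_k+1)m_k^{1/2}\max\{1,|\alpha|\}^{m_k}\|y\|.
\]
The $k$th term of $w$ is thus at most $C2^{-k}(1+\log^+|\alpha|+\log^+\|y\|)$. By Lemma~\ref{lem:dvo}, there is $y$ with $Q_ky=2^{-k}\zeta^{d_k}$ for all $k$. For this $y$ we have $t^{-d_k}f_k=4^{-k}$, so $w$ is finite. Therefore $w$ is plurisubharmonic. On $E$ every term is at most $-\log2$, so $E$ is locally pluripolar.

Suppose that $v\in\PSH(X)$ equals $-\infty$ on $E$. Let $C'=\sup_{|a|<1/2}C_a$, and fix $|a|<1/2$ and $\|y\|<1/C'$. By~\eqref{eq:nu}, $C'\nu(\alpha,y)\le1$ for all $\alpha$ in a subset of $\T$ of positive length. For such $\alpha$, the line $t\mapsto(t,\alpha,L(t))$ of Lemma~\ref{lem:line} maps the circle $|t|=2$ into $E$. Hence $v(a,\alpha,y)=-\infty$ for these $\alpha$, and therefore for all $\alpha\in\C$. Thus $v=-\infty$ on an open set, which is impossible.
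\end{proof}

For Lelong's second problem we take a set $O$ that is dense in the disc but very thin.

\begin{theorem}\label{thm:neg}
There is a negligible set in $X$ that is not a countable union of locally pluripolar sets.
\end{theorem}

\begin{proof}
Let $(b_j)_{j\ge1}$ be a dense sequence in $\D$, and put
\[
O=\bigcup_j\{\zeta\in\D:|\zeta-b_j|<e^{-10\cdot2^j}\},\qquad\sigma(t)=\sum_j2^{-j}\log|t-b_j|.
\]
The mean of $\sigma$ over $\D$ is at least $-1/2$, so $A=\{t\in\D:\sigma(t)>-1\}$ has positive area. Let $N=S\cap\{t\in A\}$.

We first show that $N$ is negligible. Since $O$ contains a disc, \eqref{eq:div} and Bernstein's inequality give $|g(t)|\le(C(1+|t|))^{d}\|g\|_O$ for polynomials of degree at most $d$, where $d\ge1$. As $m_k\le d_k$, the functions $d_k^{-1}\log|f_k|$ are locally uniformly bounded above. Their supremum $u$ is at most $0$ on $S$. Write $d=d_k=2^{5k}$ and
\[
g_k(\zeta)=\prod_{j\le5k}(\zeta-b_j)^{2^{-j}d}.
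\]
This polynomial has degree less than $d$. It is bounded by $2^d$ on $\D$, and by $2^de^{-10d}$ on the first $5k$ sets in the union defining $O$. The remaining sets have total area at most $\pi e^{-20d}$. Hence $\|g_k\|_O\le\sqrt2\,2^de^{-10d}\le e^{-9d}$. Choose $z_k\in E_k$ with $Q_kz_k=g_k/(k\|g_k\|_O)$ and $\|z_k\|\le8/k$. At any point $(t,\alpha,y)$, one of the two signs gives
\[
|f_k(t,\alpha,y\pm z_k)|\ge2^{-k}k^{-1}e^{9d_k}|g_k(t)|.
\]
Since $d_k^{-1}\log|g_k(t)|\to\sigma(t)$, we obtain $u^*(t,\alpha,y)\ge9+\sigma(t)$. Thus $u\le0<8<u^*$ on $N$.

Suppose now that $N=\bigcup_\mu N_\mu$, where the union is countable and each $N_\mu$ is locally pluripolar. We construct a countable vector space $D\subset X$ over $\mathbb Q+i\mathbb Q$ that contains bases of $\C^2$ and of all $E_k$, and has the following property. Whenever some $N_\mu$ is pluripolar in a ball with center in $D$ and rational radius, this is shown by a function that is finite at a point of $D$. Such a space is obtained by adjoining countably many points, taking the span, and repeating these two steps infinitely often.

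Then $\overline D=\C^2\oplus Y_0$ for a closed subspace $Y_0\subset Y$. There are countably many balls $B_i$ and functions $w_i\in\PSH(B_i)$, each finite at a point of $D$, such that
\begin{equation}\label{eq:cover}
N\cap\overline D\subset\bigcup_iP_i,\qquad P_i=\{x\in B_i:w_i(x)=-\infty\}.
\end{equation}
Let $(y_l)$ enumerate the $Y$-components of the points of $D$, and put $V_n=\spn\{y_1,\dots,y_n\}$. For each $i$ there is $n_i$ such that $P_i$ meets $\C^2\times V_n$ in a null set when $n\ge n_i$. For almost every $(t,y)\in\C\times V_n$, the function $w_i(t,\cdot,y)$ is then subharmonic on its convex domain, if that domain is nonempty. Hence $P_i$ also meets $\C\times\T\times V_n$ in a null set. By Fubini's theorem and~\eqref{eq:nu}, we can choose $\alpha\in\T$ and a dense sequence $(a_j)$ in $O$ such that
\begin{itemize}
\item $\nu(\alpha,y_l)<\infty$ for all $l$;
\item $\{y\in V_n:(a_j,\alpha,y)\in P_i\}$ is null in $V_n$ for all $i$, $j$, and $n\ge n_i$.
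\end{itemize}
In particular, if $B_i$ meets $\{(a_j,\alpha)\}\times Y_0$, then $w_i(a_j,\alpha,\cdot)$ is finite at some point of $\spn\{y_l\}$.

Let $L_{j,l}\colon\C\to Y_0$ be the affine map of Lemma~\ref{lem:line} with $L_{j,l}(a_j)=y_l$. Choose $\varepsilon_{j,l}>0$ such that
\[
\sum_{j,l}\varepsilon_{j,l}\bigl(\|L_{j,l}(0)\|+\|L_{j,l}(1)\|+C_{a_j}\nu(\alpha,y_l)\bigr)<1.
\]
With independent standard complex Gaussian variables $\xi_{j,l}$, define a random line in $\overline D$ by
\[
\ell(t)=\Bigl(t,\alpha,\sum_{j,l}\varepsilon_{j,l}\xi_{j,l}L_{j,l}(t)\Bigr).
\]
With positive probability $\sum\varepsilon_{j,l}|\xi_{j,l}|C_{a_j}\nu(\alpha,y_l)\le1$, and then $\ell(\C)\subset S$. At $t=a_j$, the vectors in the series include a nonzero multiple of each $y_l$. Lemma~\ref{lem:gauss}, applied in $Y_0$, shows that almost surely $\ell(a_j)\notin P_i$ for all $i$ and $j$. Fix a line with both properties.

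If the convex open set $\ell^{-1}(B_i)$ meets $\D$, it contains some $a_j$, because $O$ is dense in $\D$. Then $w_i\circ\ell$ is not identically $-\infty$ on it. Thus every set $\D\cap\ell^{-1}(P_i)$ has area zero. But $\ell(A)\subset N\cap\overline D$ and $A$ has positive area. This contradicts~\eqref{eq:cover}.
\end{proof}

\section{Countable unions of pluripolar sets}

In this section $H$ is a separable Hilbert space and $\psi(z)=\log^+\|z\|$. Fix an orthonormal basis, and let $Q_p$ be the orthogonal projection that deletes the first $p$ coordinates.

By an \emph{analytic martingale} we mean a finite sequence
\[
M_0=0,\qquad M_k=M_{k-1}+e^{i\theta_k}h_k\qquad(1\le k\le n),
\]
where the $\theta_k$ are independent and uniform on $[0,2\pi]$, and $h_k$ is an $H$-valued Borel function of $\theta_1,\dots,\theta_{k-1}$ with finitely many values. Given an open set $W\ni0$, we \emph{stop $M$ in $W$} by replacing $h_k,h_{k+1},\dots$ by zero at the first $k$ for which the circle $M_{k-1}+\T h_k$ is not contained in $W$. The result is an analytic martingale with values in $W$.

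The following description of envelopes is due to Edgar~\cite{Edg}; see also Bu and Schachermayer~\cite{BS}. We include the short proof.

\begin{lemma}\label{lem:env}
Let $\phi$ be upper semicontinuous on $H$, with $-1\le\phi\le\psi$. If $\E\phi(M_n)\ge c$ for every analytic martingale, then there is $w\in\PSH(H)$ with $w\le\phi$ and $w(0)\ge c$.
\end{lemma}

\begin{proof}
Put $\phi_0=\phi$ and $\phi_{n+1}(x)=\inf_h\frac1{2\pi}\int_0^{2\pi}\phi_n(x+e^{i\theta}h)\,d\theta$. By Fatou's lemma and induction, these means are upper semicontinuous in $(x,h)$. Hence the $\phi_n$ are upper semicontinuous, and the infimum may be taken over a fixed countable dense set. The $\phi_n$ decrease to a plurisubharmonic function $w\le\phi$.

Given $n$ and $\varepsilon>0$, we can successively choose $h_k$ so that
\[
\E\phi_{n-k}(M_k)\le\E\phi_{n-k+1}(M_{k-1})+\varepsilon/n.
\]
Indeed, take the first almost minimizing vector in the countable set, and replace all but finitely many of its values by zero. Thus $c\le\E\phi(M_n)\le\phi_n(0)+\varepsilon$.
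\end{proof}

\begin{lemma}\label{lem:path}
Let $R\ge1$ and $\eta>0$. There are sets $K(z)\ni0$, $z\in H$, with the following properties.
\begin{enumerate}
\item $\bigcup_{z\in C}K(z)$ is relatively compact for every compact set $C\subset H$.
\item If an analytic martingale takes its values in the ball $B(0,R)$, then with probability at least $1-\eta$ all the points $M_0,\dots,M_n$ lie in $K(M_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$, choose $\varepsilon_j\in(0,1)$ so that $R^2j^2\log(Rj)/\log(R/\varepsilon_j)\le2^{-j}\eta$. Let
\[
K(z)=\{x:\|x\|\le R,\text{ and }\|Q_px\|\le2/j\text{ whenever }\|Q_pz\|<\varepsilon_j\}.
\]
Since $Q_p\to0$ uniformly on compact sets, (1) holds.

Fix $j$. Put $\tau_0=0$, and let $\tau_{i+1}$ be the first time $k>\tau_i$ with $\|M_k-M_{\tau_i}\|>1/j$, or $\infty$ if there is none. By orthogonality of martingale increments,
\[
\sum_{i\ge1}\Prob(\tau_i<\infty)\le j^2\,\E\|M_n\|^2\le R^2j^2.
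\]
If $\tau_i<\infty$, let $p_i$ be the largest $p\ge0$ with $\|Q_pM_{\tau_i}\|>1/j$, provided that such a $p$ exists. It does not exist for $i=0$. The function $\log(\|Q_px\|/R)$ is plurisubharmonic and negative on $B(0,R)$. Conditionally on the past at time $\tau_i$, the submean inequality therefore shows that the event $\|Q_{p_i}M_n\|<\varepsilon_j$ has probability at most $\log(Rj)/\log(R/\varepsilon_j)$. The union of these events over all $i$ and $j$ has probability at most $\eta$.

Outside this union, suppose that $\|Q_pM_n\|<\varepsilon_j$. Then $p>p_i$ whenever $p_i$ exists. Thus $\|Q_pM_{\tau_i}\|\le1/j$ for all finite $\tau_i$, and so $\|Q_pM_k\|\le2/j$ for all $k$. This proves (2).
\end{proof}

\begin{theorem}\label{thm:growth}
Let $v\in\PSH(H)$ and $v(0)=0$. There is $w\in\PSH(H)$ such that $w\le\psi$ and $w=-\infty$ on $\{v=-\infty\}$.
\end{theorem}

\begin{proof}
Fix $\eta\in(0,1)$, put $r=e^{1/\eta}$, and apply Lemma~\ref{lem:path} with $R=4r$. Define
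\[
\Lambda(z)=\sup\{v(x+\lambda(x'-x)):x,x'\in K(z),\ |\lambda|=1\}.
\]
By Lemma~\ref{lem:path}(1), $\Lambda$ is bounded above on every convergent sequence, and hence it is locally bounded above. The open set
\[
G=\bigcup_{m\ge1}\bigl(\operatorname{int}\{\Lambda<m\}\cap\{v<-4^m/\eta\}\bigr)
\]
therefore contains $\{v=-\infty\}$. We claim that every analytic martingale satisfies
\begin{equation}\label{eq:hit}
\Prob(M_n\in G)\le\eta\,\E\psi(M_n)+2\eta.
\end{equation}

By Doob's inequality, the event $\max_k\|M_k\|>r$ has probability at most $\eta\,\E\psi(M_n)$. Outside it, stopping in $B(0,R)$ does not change the path. After discarding a further event of probability at most $\eta$, we may thus assume that the path lies in $K(M_n)$. If also $M_n\in G$, then for some $m$ all the circles $M_{k-1}+\T h_k$ lie in $\{v<m\}$, and $v(M_n)<-4^m/\eta$. Then $v(M^{m}_n)<-4^m/\eta$, where $M^m$ denotes $M$ stopped in $\{v<m\}$. The variable $m-v(M_n^m)$ is positive and has mean at most $m$. Hence the last event has probability at most $m4^{-m}\eta$. Summing over $m$ proves~\eqref{eq:hit}.

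Lemma~\ref{lem:env}, applied to $\phi=\eta\psi-\mathbf 1_G$, gives $w_\eta\in\PSH(H)$ with $w_\eta\le\eta\psi-\mathbf 1_G$ and $w_\eta(0)\ge-2\eta$. The function $w=\sum_{l\ge1}w_{2^{-l}}$ satisfies $w\le\psi$ and $w(0)\ge-2$, and it equals $-\infty$ wherever $v$ does.
\end{proof}

\begin{corollary}\label{cor:union}
Let $E_1,E_2,\dots$ be pluripolar subsets of $H$. There is $w\in\PSH(H)$ with $w\le\psi$ and $w=-\infty$ on $\bigcup_iE_i$.
\end{corollary}

\begin{proof}
Translating $\psi$ changes it by a bounded function. Theorem~\ref{thm:growth} therefore gives $w_i\in\PSH(H)$ with $w_i\le\psi$ and $w_i=-\infty$ on $E_i$. For each $i$, choose a point where $w_i$ is finite. Lemma~\ref{lem:gauss}, applied to small multiples of these points, gives a point $z$ where all the $w_i$ are finite. Choose $c_i>0$ with $\sum c_i=1$ and $\sum c_i|w_i(z)|<\infty$, and put $w=\sum c_iw_i$.
\end{proof}

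\section{Open problems and future directions}

Our results leave the following questions unanswered.

\begin{question}
\textbf{Holomorphic homeomorphisms.}
The maps of Theorem~\ref{A} have discontinuous inverses. Must a holomorphic homeomorphism between domains in $\ell^2$ be biholomorphic?
\end{question}

\begin{question}
\textbf{Quadratic maps and other source spaces.}
Is there a continuous quadratic bijection of $\ell^2$ whose inverse is not holomorphic? Does every infinite-dimensional Banach space admit a holomorphic bijection onto itself that is not biholomorphic?
\end{question}

\begin{question}
\textbf{Countable unions beyond Hilbert spaces.}
Lemma~\ref{lem:path} uses orthogonality to bound the number of large oscillations of a bounded analytic martingale. No such bound holds in $c_0$. Is a countable union of pluripolar subsets of $c_0$ pluripolar?
\end{question}

\begin{thebibliography}{99}

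\bibitem{ACPV} P. \AA hag, R. Czy\.z, A. Per\"al\"a, and J. Virtanen, \emph{Maximal plurisubharmonic functions and Fujii--Seo determinants in Hilbert spaces}, arXiv:2605.10742.

\bibitem{Aur} V. Aurich, \emph{Bifurcation of the solutions of holomorphic Fredholm equations and complex analytic graph theorems}, Nonlinear Anal. \textbf{6} (1982), 599--613.

\bibitem{Bat} S. M. Bates, \emph{On smooth, nonlinear surjections of Banach spaces}, Israel J. Math. \textbf{100} (1997), 209--220.

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{BS} S. Bu and W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{Cle} G. R. Clements, \emph{Implicit functions defined by equations with vanishing Jacobian}, Trans. Amer. Math. Soc. \textbf{14} (1913), 325--342.

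\bibitem{Coe} G. C\oe ur\'e, \emph{Fonctions plurisousharmoniques sur les espaces vectoriels topologiques et applications \`a l'\'etude des fonctions analytiques}, Ann. Inst. Fourier \textbf{20} (1970), 361--432.

\bibitem{DMV} S. Dineen, R. Meise, and D. Vogt, \emph{Characterization of nuclear Fr\'echet spaces in which every bounded set is polar}, Bull. Soc. Math. France \textbf{112} (1984), 41--68.

\bibitem{DGZ} S. Dinew, V. Guedj, and A. Zeriahi, \emph{Open problems in pluripotential theory}, arXiv:1511.00705.

\bibitem{DH} T. D. Do and P. H. Hiep, \emph{Local-to-global maximality for plurisubharmonic functions with locally analytic singularities}, arXiv:2610.05937.

\bibitem{Dou} A. Douady, \emph{A remark on Banach analytic spaces}, Symposium on Infinite-Dimensional Topology, Ann. of Math. Studies 69, Princeton Univ. Press, 1972.

\bibitem{Edg} G. A. Edgar, \emph{Analytic martingale convergence}, J. Funct. Anal. \textbf{69} (1986), 268--280.

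\bibitem{Glo} J. Globevnik, \emph{The range of vector-valued analytic functions}, Ark. Mat. \textbf{14} (1976), 113--118.

\bibitem{HS} L. F. Heath and T. J. Suffridge, \emph{Starlike, convex, close-to-convex, spirallike, and $\Phi$-like maps in a commutative Banach algebra with identity}, Trans. Amer. Math. Soc. \textbf{250} (1979), 195--212.

\bibitem{Jos} B. Josefson, \emph{On the equivalence between locally polar and globally polar sets for plurisubharmonic functions on $\C^n$}, Ark. Mat. \textbf{16} (1978), 109--115.

\bibitem{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kis} C. O. Kiselman, \emph{Croissance des fonctions plurisousharmoniques en dimension infinie}, Ann. Inst. Fourier \textbf{34} (1984), 155--183.

\bibitem{Lel} P. Lelong, \emph{Fonctions plurisousharmoniques dans les espaces vectoriels topologiques}, S\'eminaire Pierre Lelong 1967--1968, Lecture Notes in Math. 71, Springer, 1968.

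\bibitem{Mil} V. D. Milman, \emph{A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies}, Funct. Anal. Appl. \textbf{5} (1971), 288--295.

\bibitem{Muj} J. Mujica, \emph{Complex Analysis in Banach Spaces}, North-Holland, 1986.

\bibitem{OP} R. I. Ovsepian and A. Pe\l czy\'nski, \emph{On the existence of a fundamental total and bounded biorthogonal sequence in every separable Banach space, and related constructions of uniformly bounded orthonormal systems in $L^2$}, Studia Math. \textbf{54} (1975), 149--159.

\bibitem{Sic} J. Siciak, \emph{Extremal plurisubharmonic functions in $\C^N$}, Ann. Polon. Math. \textbf{39} (1981), 175--211.

\bibitem{Suf} T. J. Suffridge, \emph{Starlike and convex maps in Banach spaces}, Pacific J. Math. \textbf{46} (1973), 575--589.

\end{thebibliography}

\end{document}
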